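\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\nn}[1]{[\![#1]\!]}
\newcommand{\cL}{\mathcal{L}}

\title{Ferromagnetism in Hubbard Chains:\\ Exact Low Density Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1995 M\"uller--Hartmann proposed to approach metallic ferromagnetism from the limit of low density. Working in a continuum limit and at infinite coupling, he argued that the $t-t'$ Hubbard chain is fully polarized if its band has two minima. Here the dilute problem is solved on the lattice, for generic hopping of finite range, at finite coupling and at fixed positive density in the thermodynamic limit. A second minimum turns out to be unnecessary. With one quadratic minimum the ground state is a saturated ferromagnetic metal if the singlet scattering length is positive, and it is not saturated if this length is negative. With a quartic minimum, or with any number of non--resonant valleys, every repulsion suffices. For the $t-t'$ chain the critical coupling tends to $2t^{1/2}(t+4t')^{3/2}/|t'|$ if $-t/4\le t'<0$, and to zero if $t'<-t/4$. The proof compares the electrons with spinless fermions carrying a spin chain, in such a way that all errors vanish on polarized states.

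PACS numbers: 71.10.Fd, 75.10.Lp
\end{abstract}

More than sixty years after the Hubbard model was proposed \cite{gutz,hubb,kana}, rigorous results on its metallic ferromagnetism remain scarce. Saturation is established for one hole at infinite coupling \cite{nag}, and for flat and nearly flat bands at special fillings \cite{mielke,tas}. The metallic examples of \cite{tt07,llw} use several bands and infinite interactions. In the single conducting band of \cite{tt16} the carrier density has to vanish as the volume grows. These results leave open the question raised by M\"uller--Hartmann's low density route \cite{mh}:
\begin{itemize}
\item For which band structures, and above which repulsion, is a dilute Hubbard band fully polarized?
\end{itemize}

Chains with nearest neighbor hopping are excluded by the Lieb--Mattis theorem \cite{lm}. M\"uller--Hartmann added a second neighbor amplitude $t'<-t/4$, which splits the band minimum. He identified the continuum limit with that of a two--orbital model, and showed the latter to be ferromagnetic at $U=\infty$. This does not control the lattice corrections, which at any fixed density compete with arbitrarily soft spin waves. Perturbation theory gives ferromagnetism also for $U=\infty$ and $t'\to0^-$ \cite{sig}, and numerical work finds a large ferromagnetic region at finite $U$ \cite{pieri,dn,nso}. For a single minimum the numerical conclusions differ. Pieri {\it et al.}\ found no ferromagnetism at low density \cite{pieri}, while Daul and Noack found a critical coupling that appeared to vanish with the density \cite{dn}. In two dimensions, recent calculations indicate that several minima are not sufficient \cite{wp}.

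A hint comes from continuum gases on a line. There the low density exchange is set by the difference of the even and odd scattering lengths \cite{gir}. Agerskov, Reuvers and Solovej proved the corresponding energy expansion \cite{ars}; for their repulsive scalar potentials the exchange is never ferromagnetic. We will see that on a lattice it can have either sign. An energy expansion cannot decide whether the polarization is complete at a fixed density, however, and most of our work goes into this point.

We consider the chain
\begin{equation}\label{H}
H=\sum_{q\sigma}\epsilon(q)c^\dagger_{q\sigma}c_{q\sigma}+U\sum_x n_{x\uparrow}n_{x\downarrow},\qquad 0<U\le\infty,
\end{equation}
with real hopping of finite range. Thus $\epsilon$ is a nonconstant even trigonometric polynomial, and we put $\min\epsilon=0$. We write $s(q)=2-2\cos q$, and $\int$ stands for $\int_{-\pi}^{\pi}dq/2\pi$.

A {\it ground state} of density $n$ is a translation invariant state $\omega$ of the infinite chain that has the least energy per site, $e(n)$, at that density. For $U=\infty$ double occupancy is forbidden. A state is {\it saturated} if the electrons in every finite set of sites have maximal total spin with probability one. Equivalently,
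\[
\omega(B_{xy}^\dagger B_{xy})=0\quad\mbox{for all }x,y,\qquad B_{xy}=c_{x\uparrow}c_{y\downarrow}-c_{x\downarrow}c_{y\uparrow}.
\]
No orbital is doubly occupied in such a state, so its spin--summed momentum distribution is at most one. Its energy is therefore at least the energy $e_F(n)$ of the spinless Fermi sea, with equality only if the two momentum distributions agree.

We distinguish three shapes of the band bottom.
\begin{itemize}
\item[(A)] The only zero of $\epsilon$ is $q=0$, and $\epsilon(q)\sim\tilde tq^2$ with $\tilde t>0$. We then put
\begin{equation}\label{G}
G=\frac12\int\left(\frac1{\epsilon(q)}-\frac1{\tilde t\,s(q)}\right).
\end{equation}
\item[(B)] The only zero is $q=0$, and it has order four.
\item[(C)] There are two or more zeros $k_\alpha$, all of order two, and they are non--resonant in the following sense. Call an unordered pair $\{\alpha,\beta\}$ isolated if no other pair has the same sum $k_\alpha+k_\beta$ modulo $2\pi$. Every pair $\{\alpha,\alpha\}$ is isolated, and the isolated pairs with $\alpha\ne\beta$ form a connected graph on the set of valleys.
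\end{itemize}
A single zero at $\pi$ is moved to $0$ by a gauge transformation. Two valleys $\pm k_0$ satisfy (C) unless $k_0=\pi/2$. Hence (A) and (C) cover an open dense set of hoppings of any given range. Our result is the following.
\begin{itemize}
\item {\bf Theorem.} Assume (A) with $1/U+G<0$, or (B) or (C) with any $U>0$. There is $n_0>0$ such that for $0<n<n_0$ one has $e(n)=e_F(n)$, and every ground state is saturated and has the momentum distribution of the spinless Fermi sea.

In cases (A) and (B) there is also $N_0$ such that, on a ring of $L$ sites with an odd number $N_0\le N\le n_0L$ of electrons, the ground states form a single multiplet with $S=N/2$.

Assume instead (A) with $1/U+G>0$. Then $e(n)\le e_F(n)-cn^4$ for some $c>0$ and all small $n$, and no ground state of small density is saturated.
\end{itemize}

For the $t-t'$ chain with $t>0$ the dispersion $-2t\cos q-2t'\cos2q$ equals $s\,(t+4t'-t's)$ up to a constant. If $t'>-t/4$ we are in case (A), with $\tilde t=t+4t'$ and
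\[
G=\frac{t'}{2\tilde t}\int\frac1{\tilde t-t's}=\frac{t'}{2\,t^{1/2}\,\tilde t^{\,3/2}}.
\]
The point $t'=-t/4$ is case (B), and $t'<-t/4$ is case (C). Saturation of the ground states persists when $U$ is increased, so there is a critical coupling $U_c(n)$, and
\begin{equation}\label{Uc}
\lim_{n\to0}U_c(n)=\begin{cases}
0,& t'<-t/4,\\
2\,t^{1/2}(t+4t')^{3/2}/|t'|,& -t/4\le t'<0,\\
\infty,& t'\ge0.
\end{cases}
\end{equation}

\bigskip
We begin the proof by separating charge and spin, as is customary at $U=\infty$ \cite{os,sig}, but we keep the doubly occupied sites. It suffices to prove saturation for finite $U$, because a state without double occupancy has the same energy for all $U$. Until we come to case (C), $\epsilon\ge0$ has a single zero at $q=0$, of order $2p$ with $p=1$ or $2$. Evenness of $\epsilon$ will not be used before the two--electron problem.

Take a ring of $L$ sites; sums over sites run over one period. Call the doubly occupied sites {\it doublons}. The basis vector with doublons on $\Omega$ and single electrons of spins $\sigma_1,\dots,\sigma_m$ on $0\le x_1<\dots<x_m<L$ is mapped to
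\[
|\Omega\rangle\otimes a^\dagger_{x_1}\cdots a^\dagger_{x_m}|0\rangle\otimes|\sigma_1\dots\sigma_m\rangle .
\]
This defines an isometry $\Psi\mapsto\Phi$. The middle factor lies in the full Fock space of spinless fermions, which we call {\it particles}. The operators $a_x$ act on it alone.

Let $T|\sigma_1\dots\sigma_m\rangle=|\sigma_m\sigma_1\dots\sigma_{m-1}\rangle$ and extend the field to $\mathbb Z$ by $a_{x+L}=a_xT^{-1}$. Let $P_i$ be the singlet projector of the spins $i,i+1$ modulo $m$, with $P_i=0$ if $m<2$. Let $\nu(z)$ count the particles on $0,\dots,z-1$, with $\nu(z+L)=\nu(z)+\nu(L)$, and put $P_{z,j}=P_{\nu(z)+j}$. Thus $P_{z,0}$ acts on the two spins on either side of $z$, and $P_{z,1}$ on the first two spins from $z$ onward. Moving the origin only relabels the spins, so a given interval may be assumed not to contain the seam of the ring. From $TP_iT^{-1}=P_{i+1}$ we get
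\begin{equation}\label{shift}
P_{z,j}a_x=a_xP_{z,j+l},\qquad P_{z,j}a^\dagger_x=a^\dagger_xP_{z,j-l}\qquad(lL\le x-z<(l+1)L).
\end{equation}

For a family of vectors $v=(v_z)$ define
\[
\|v\|_j^2=\sum_z\|P_{z,j}v_z\|^2,\qquad \nn{v}=\sup_j\|v\|_j .
\]
We regard $\Phi$ as a constant family. For a function $h$ on $\mathbb Z$, $a(h)$ denotes the family $a_z(h)=\sum_x\overline{h(x-z)}\,a_x$. By (\ref{shift}),
\begin{equation}\label{star}
\nn{a(h)v},\ \nn{a^\dagger(h)v}\le\|h\|_*\nn{v},\qquad \|h\|_*=\sum_l(1+|l|)\,\|h1_{[lL,(l+1)L)}\|_2 .
\end{equation}

In an eigenspace of $T$ the particles have momenta $q$ on a shifted grid of spacing $2\pi/L$, with occupation numbers $n_q$. For a chemical potential $\mu=k^{2p}$ and a normalized $\Psi$ put
\[
K=\Big\langle\sum_q\big[(\epsilon-\mu)_+n_q+(\mu-\epsilon)_+(1-n_q)\big]\Big\rangle,\qquad
\Xi=\Big\langle\sum_q(\mu-\epsilon)_+\Big\rangle .
\]
Then $\langle\sum_q(\epsilon-\mu)n_q\rangle=K-\Xi$, and $K\ge0$ is the excitation energy of the spinless sea. Given $\eta>0$, there is $A\ge1$ such that
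\begin{equation}\label{Kb}
\Big\langle\sum_{|q|\ge Ak}\epsilon\, n_q\Big\rangle\le(1+\eta)K,\qquad
\mu\Big\langle\sum_{|q|\le k/A}(1-n_q)\Big\rangle\le2K .
\end{equation}
These are the only properties of $K$ that our estimates use. Throughout, $k$ is small and $kL$ is large, and $o(1)$ refers to $k\to0$, $kL\to\infty$. Constants do not depend on $k$, $L$ or $\Psi$ unless we say so.

\bigskip
Our first task is to control all singlets in the spin chain by those that occur at contact. Put
\[
\tau=\sum_i\|P_i\Phi\|^2,\quad Y=\nn{\Phi},\quad \Gamma=\sum_z\|P_{z,1}a_{z+1}a_z\Phi\|^2,\quad \kappa^2=\frac K{k\mu}.
\]
\begin{itemize}
\item With $\gamma=3$ for $p=1$ and $\gamma=23/5$ for $p=2$,
\begin{gather}
Y+(\tau/k)^{1/2}\le C(\|\Phi\|_0+\kappa),\label{P1}\\
\tau+kY^2\le Ck^{-\gamma}(K+\Gamma).\label{P2}
\end{gather}
\end{itemize}

For a Schwartz function $F$ on $\mathbb R$ let $a[F]=a(h)$ with $h(x)=k^{1/2}F(kx)$. The restriction of $h$ to $\{x:kx\in J\}$, with $J$ a fixed finite union of intervals, has $*$--norm at most $C\|F\|_{L^2(J)}+o(1)$. Fix a real even Schwartz function $Z$ with $0\le\hat Z\le1$, $\hat Z=1$ on $[-A,A]$ and $\hat Z=0$ outside $[-2A,2A]$. Put $a^<=k^{1/2}a[Z]$ and $a^>=a-a^<$, so that $a^<$ multiplies the mode $q$ by $\hat Z(q/k)$. Call $F$ {\it filled} if $\hat F$ is supported in $[-1/A,1/A]$. By (\ref{Kb}),
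\begin{equation}\label{ph}
\sum_z\|a_z^\dagger[F]\Phi\|^2\le C_F\kappa^2\quad(F\mbox{ filled}),\qquad \sum_z\|a^>_z\Phi\|^2\le Ck\kappa^2 .
\end{equation}
The anticommutation relations give
\begin{equation}\label{car}
a^\dagger[F]a[\tilde F]+a[\tilde F]a^\dagger[F]=\langle\tilde F,F\rangle+\sum_l\zeta_lT^l,\qquad \sum_l(1+|l|)|\zeta_l|=o(1).
\end{equation}
Applied to $v$, the last term contributes only $o(1)\nn v$.

To prove (\ref{P1}), let $E_z$ project onto the configurations with no particle within distance $\rho/k$ of $z$. Apply (\ref{car}) to $\Phi$ with $\tilde F=F$ filled and normalized. In $E_za_z^\dagger[F]$ only the part of $F$ outside $[-\rho,\rho]$ survives. For large fixed $\rho$, (\ref{star}) and (\ref{ph}) therefore give $\|E\Phi\|_j\le Y/2+C\kappa$. Between two consecutive particles there are at most $2\rho/k+2$ sites with $E_z=0$, so $\|(1-E)\Phi\|_j^2\le(2\rho/k+2)\tau$. Hence
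\[
Y\le C\big((\tau/k)^{1/2}+\kappa\big).
\]
In the other direction, $\tau=\|a\Phi\|_1^2$. Let $\bar a_z$ be the average of $a_x$ over the $\lceil\delta/k\rceil$ sites just left of $z$, and write $a=\bar a+(a-\bar a)^<+(a-\bar a)^>$. By (\ref{shift}), $\|\bar a\Phi\|_1\le(k/\delta)^{1/2}\|\Phi\|_0$. The test function of the second term has $*$--norm at most $C\delta k^{1/2}$, and the third term is covered by (\ref{ph}). Thus
\[
(\tau/k)^{1/2}\le\delta^{-1/2}\|\Phi\|_0+C\delta Y+C\kappa .
\]
A small fixed $\delta$ gives (\ref{P1}).

For (\ref{P2}) we remove two particles at contact and put them back on opposite sides of $z$. This needs filled functions that are concentrated on one side. Given $F(0)$, $F'(0)$ and either half--line, there are filled $F$ with these values and arbitrarily small $L^2$ norm on that half--line. To see this we show that the triples $(F(0),F'(0),F|_{\mathbb R_-})$ are dense in $\mathbb C^2\oplus L^2(\mathbb R_-)$. A functional annihilating them yields $g\in L^2(\mathbb R_-)$ with $\hat g(q)=c_0+c_1q$ on an interval. Then $(\hat g-c_0-c_1q)/(q+i)^2$ lies in the Hardy space $H^2$ of the upper half--plane and vanishes on a boundary interval, so it vanishes identically. As $\hat g\in L^2$, the functional is zero. The exact values at $0$ are restored by adding small multiples of two fixed filled functions, and reflection gives the other half--line.

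If $F$ has norm at most $\delta$ on $\mathbb R_-$, then by (\ref{shift})
\begin{equation}\label{side}
\|a^\dagger[F]v\|_j\le C_F\|v\|_j+(C\delta+o(1))\nn v ,
\end{equation}
where $C$ does not depend on $F$. If $F$ is small on $\mathbb R_+$ instead, the same holds with $\|v\|_{j+1}$ on the right. Put $Z_1(x)=(Z(x-k)-Z(x))/k$, so that $a^<_{z+1}-a^<_z=k^{3/2}a_z[Z_1]$. For filled $F$ we have $\langle Z,F\rangle=F(0)$ and $\langle Z_1,F\rangle=F'(0)+o(1)$.

Take $F_1$ filled, with $F_1(0)=1$ and norm at most $\delta_1$ on $\mathbb R_+$. Apply (\ref{car}) to $\Phi$ with $\tilde F=Z$, and put $v=a[Z]\Phi$. Then
\[
\|\Phi\|_0\le C_{F_1}(\|v\|_1+\kappa)+(C\delta_1+o(1))Y .
\]
Next take $F_2$ filled, with $F_2(0)=0$, $F_2'(0)=1$ and norm at most $\delta_2$ on $\mathbb R_-$. Apply (\ref{car}) to $v$ with $\tilde F=Z_1$. Since $F_2(0)=0$, $a^\dagger[F_2]$ anticommutes with $a[Z]$ up to $o(1)$, and (\ref{ph}) applies again:
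\[
\|v\|_1\le C_{F_2}(\|a[Z_1]v\|_1+\kappa)+(C\delta_2+o(1))Y .
\]
Choose first $\delta_1$ and then $\delta_2$ so small that (\ref{P1}) absorbs the terms in $Y$. We obtain
\begin{equation}\label{low}
Y+(\tau/k)^{1/2}\le C\big(\|a[Z_1]a[Z]\Phi\|_1+\kappa\big).
\end{equation}

It remains to remove the momentum cutoff. Let $a'_z$ be $a_{z+r}-a_z$ with fixed $r$, and put $\iota=1$. For later use we also allow $a'$ to be the field of a second chain obeying (\ref{Kb}), with $\iota=0$. Split $a'=a'^{\rm lo}+a'^{\rm hi}$ sharply at $|q|=\lambda=k^{2p/(2p+1)}$. Then
\[
a'a-a'^<a^<=a'^{\rm hi}a+a'^{\rm lo}a^>+(a'^{\rm lo}-a'^<)a^< .
\]
The squared operator norms of $a$, $a'^{\rm lo}$ and $a^<$ are at most $1$, $C\lambda^{2\iota+1}$ and $Ck$. The other factor in each term contains only momenta $|q|\ge Ak$. We move it next to $\Phi$ and use (\ref{Kb}), which gives
\begin{equation}\label{rem}
\sum_z\|(a'_za_z-a'^<_za^<_z)\Phi\|^2\le C(\lambda^{2\iota-2p}+\lambda^{2\iota+1}k^{-2p})K=2C\lambda^{2\iota-2p}K .
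\end{equation}
For $r=1$ we have $a'_za_z=a_{z+1}a_z$ and $a'^<a^<=k^2a[Z_1]a[Z]$. So (\ref{low}) yields $\tau+kY^2\le Ck^{-3}(\Gamma+\lambda^{2-2p}K)+Ck^{-2p}K$, which implies (\ref{P2}).

\bigskip
We now compare the electrons with the particles locally. Let $R\ge2$ be at least the hopping range. For small $\delta$ the polynomial $\epsilon-\delta s^p$ is nonnegative. By the Fej\'er--Riesz theorem it is the squared modulus of the Fourier transform of a function on $\{0,\dots,R\}$. Hence $\epsilon=|\hat\ell|^2$ for a vector valued $\ell$ on $\{0,\dots,R\}$ whose components include nonzero multiples of all the $p$th differences that fit into this interval. Sums over components will be implicit. With $I_x=[x,x+R]$, put
\[
H_x=\sum_\sigma c^\dagger_{x\sigma}(\ell)c_{x\sigma}(\ell)+\frac U{R+1}\sum_{y\in I_x}n_{y\uparrow}n_{y\downarrow},\qquad H_x^0=a_x^\dagger(\ell)a_x(\ell),
\]
where $c_{x\sigma}(\ell)$ is defined like $a_x(\ell)$. Let $W_x=H_x-H_x^0$, as a quadratic form on the electron states. If $D$ is the mean number of doublons, then
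\begin{equation}\label{id}
\langle H-\mu N\rangle+\Xi=K-2\mu D+\sum_x\langle W_x\rangle .
\end{equation}

For an interval $I$ with left end $z$ and $N_I$ particles, let $\Pi_I$ project onto the states in which the electrons of $I$ do not have maximal spin. It equals $1$ if $I$ contains a doublon. Otherwise it projects onto the span of the ranges of $P_{z,j}$, $1\le j<N_I$. Define $\Pi'_I$ in the same way with $1\le j\le N_I$, so that $a_x\Pi_I=\Pi'_Ia_x$ for $x\in I$. For $r$ consecutive spins, the projector $\Pi$ onto the complement of the symmetric states obeys
\begin{equation}\label{perm}
\|\Pi v\|^2\le4r^3\sum_{j=1}^{r-1}\|P_jv\|^2 .
\end{equation}
Indeed, $1-\Pi$ is the average of all permutations, and each permutation is a product in which no adjacent transposition $1-2P_j$ occurs more than $r$ times.

Write $\Pi_x=\Pi_{I_x}$ and $\Delta=\sum_x\|\Pi_x\Phi\|^2$, and note that $\Gamma,D\le\Delta$. Both $H_x$ and $H_x^0$ commute with $\Pi_x$, and they agree on its kernel. Moreover, $H_x$ is strictly positive on the range of $\Pi_x$. For if $H_x\Psi=0$, the electrons in $I_x$ occupy only orbitals that are polynomials of degree less than $p$. On these orbitals the operators $c_{y\uparrow}c_{y\downarrow}$, $y\in I_x$, span all singlet annihilators, because $1,y,y^2$ are independent on $I_x$. Hence $\Pi_x\Psi=0$. The window has finitely many states and $H^0_x$ is bounded, so for some $c>0$
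\begin{equation}\label{raw}
\langle W_x\rangle\ge c\|\Pi_x\Phi\|^2-(1-c)\|\Pi'_{I_x}a_x(\ell)\Phi\|^2 .
\end{equation}

We split the last term into high and low momenta. By (\ref{Kb}),
\begin{equation}\label{budget}
\sum_x\|a_x^>(\ell)\Phi\|^2\le(1+\eta)K .
\end{equation}
For the low momenta we must keep the projector. Let $I$ have fixed length and left end $z$. Let $\Pi''_I$ be the part of $\Pi'_I$ on which $I$ contains a doublon or at least two particles, and put
\[
\tau_r(I)=\sup_j\sum_z\|1_{N_I\ge r}P_{z,j}\Phi\|^2 .
\]
Removing a particle cannot increase $N_I$, so $1_{N_I\ge r}a_z(h)=1_{N_I\ge r}a_z(h)1_{N_I\ge r}$. Together with (\ref{shift}) and (\ref{perm}) this gives
\begin{equation}\label{err}
\begin{split}
\sum_z\|\Pi'_Ia_z(h)\Phi\|^2&\le C_I\|h\|_*^2(D+\tau_1(I)),\\
\sum_z\|\Pi''_Ia_z(h)\Phi\|^2&\le C_I\|h\|_*^2(D+\tau_2(I)).
\end{split}
\end{equation}
Here $\tau_1(I)\le|I|\tau$, since each particle is the first one in at most $|I|$ translates of $I$. As $\hat\ell$ vanishes to order $p$ at $0$, $a^<(\ell)=a(h)$ with $\|h\|_*^2\le Ck^{2p+1}$. Use $\|u+v\|^2\le(1+\eta)\|u\|^2+(1+\eta^{-1})\|v\|^2$ in (\ref{raw}), with $\eta$ chosen so that $(1-c)(1+\eta)^2\le1-c/2$. We arrive at
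\begin{equation}\label{rough}
K-2\mu D+\sum_x\langle W_x\rangle\ge\frac c2(K+\Delta)-Ck^{2p+1}(\tau+D).
\end{equation}
For $p=2$ the error is $O(k^{2/5})(K+\Delta)$ by (\ref{P2}). In case (B) we have thus shown that, for some $c'>0$,
\begin{equation}\label{master}
\langle H-\mu N\rangle+\Xi\ge c'(K+\Delta).
\end{equation}

\bigskip
For $p=1$ the error in (\ref{rough}) has the same order as the gain. This has to be so, since the outcome in case (A) depends on $U$, and it is decided by two--electron scattering. For a function $u$ of the relative coordinate put $u^o(r)={\rm sgn}(r)u(r)$, $(\cL u)(r)=\sum_y\overline{\ell(y)}u(r+y)$ and
\[
w(u)=2\sum_r\big(|\cL u(r)|^2-|\cL u^o(r)|^2\big)+U|u(0)|^2 .
\]
This depends only on the values of $u$ for $|r|\le R$. If $u=b|r|+\chi$ with $\chi$ even and $\nabla\chi\in\ell^2$, define ${\cal E}(u)=w(u)+2\|\cL(u^o-br)\|^2$. Let $g$ have the smooth Fourier transform $\hat g=2/s-2\tilde t/\epsilon$, so that $g(0)=-4\tilde tG$. Then
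\begin{equation}\label{E}
{\cal E}(u)=2\|\cL(\chi-bg)\|^2+U\Big|\chi(0)-\frac{4\tilde tb}U\Big|^2-16\tilde t^{\,2}|b|^2\Big(\frac1U+G\Big).
\end{equation}
The minimizer behaves at large distances like $|r|+4\tilde t(1/U+G)$. The singlet scattering length is therefore $-4\tilde t(1/U+G)$.

Both sides of (\ref{E}) are continuous in the norm $|\chi(0)|+\|\nabla\chi\|$, in which finitely supported functions are dense. So we may take $\chi$ finitely supported, and by scaling $b=1$. The vector $\cL r$ is constant, of squared length $\tilde t$, and $\sum_r\cL\chi^o=0$. Hence
\begin{equation}\label{E2}
{\cal E}(u)=2\sum_r\big(|\cL u(r)|^2-\tilde t\,\big)+U|\chi(0)|^2 .
\end{equation}
Write $\epsilon=sf$, and let $f_j$ be the Fourier coefficients of $f$. The gradient of $|r|$ is a step function, which gives
\[
\sum_r\big(\big|\cL|r|\big|^2-\tilde t\,\big)=-2\sum_j|j|f_j=4\int\frac{f-\tilde t}s .
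\]
Also, $s$ applied to $|r|$ is $-2\delta_{r0}$. Thus
\[
{\cal E}(u)=8\int\frac{f-\tilde t}s-8\,{\rm Re}\int(f-\tilde t)\hat\chi+2\int\epsilon|\hat\chi|^2-8\tilde t\,{\rm Re}\,\chi(0)+U|\chi(0)|^2 .
\]
Completing the two squares, with $\hat g=2(f-\tilde t)/\epsilon$, gives (\ref{E}).

A singlet pair has a symmetric wave function $\psi(x,y)$, and the corresponding particle wave function is $\phi={\rm sgn}(x-y)\psi$. For such a pair $\sum_x\langle W_x\rangle$ equals $w(\psi):=\sum_yw(\psi(y+\cdot\,,y))$. We need a local form of (\ref{E}) in which the kinetic energy of a constant slope is not used.
\begin{itemize}
\item If $1/U+G<0$, there are $d$ and $c>0$ such that every finitely supported symmetric $\psi$ satisfies, with $\cL$ acting on $x$,
\begin{equation}\label{two}
w(\psi)+2(1-c)\sum_y\min_\beta\sum_{|x-y|\le d}|\cL\phi(x,y)-\beta|^2\ge c\sum_{|x-y|\le R}|\psi(x,y)|^2 .
\end{equation}
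\end{itemize}
A Fourier transform in $y$ at fixed $r=x-y$ reduces this to the same inequality for functions $u(r)$ with $u(-r)=e^{-i\varphi r}u(r)$, where $\varphi$ is the total momentum. Suppose it fails for every $d$, with $c=1/d$. Normalize the counterexamples by $\sum_{|r|\le R}|u|^2=1$. Then $w(u)$, the minimal sum of squares and the optimal $\beta$ stay bounded. Since $\cL$ has $\nabla$ as a component, $u$ is locally bounded. A subsequence converges pointwise, along with $\varphi$ and $\beta$, and Fatou's lemma gives for the limit
\[
u\ne0,\qquad w(u)+2\|\cL u^o-\beta\|^2\le0 .
\]
In particular $\nabla u^o-b\in\ell^2$ for a constant $b$. As $\cL$ is $\nabla$ followed by a finite convolution, $\cL u^o-\beta=\cL(u^o-br)$. If $b=0$, the inequality reads $2\|\cL u\|^2+U|u(0)|^2\le0$, which forces $u=0$. If $b\ne0$, then $u^o(r)=br+o(|r|)$, and the symmetry of $u$ requires $e^{i\varphi}=1$. So $u$ is even and ${\cal E}(u)\le0$, contrary to (\ref{E}). This proves (\ref{two}).

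To use (\ref{two}) for many electrons we slide a box $\Lambda=[z,z+M)$ along the ring, with $M\gg d+R$. It contains $M-R$ windows $I_x$. Their $W_x$ and $H_x^0$ conserve the electron number and the spin of the box, so the following three parts of $\Psi$ can be treated separately.

If the spin of the box is maximal, all these $W_x$ vanish. If it is not maximal and the box holds at least three electrons, we use (\ref{raw}). If the box holds a singlet pair, we apply (\ref{two}) to its wave function, extended by zero, with the rest of the system as a spectator. Windows that stick out of the box, and terms with $y$ within $d+R$ of an end, are bounded by $C_d\sum_J\|\Pi_J\Phi\|^2$. Here $J$ runs over the two end intervals of $\Lambda$ of length $2(d+R)+1$. In all other terms we may choose for $\beta$ any vector independent of $x$.

Put $v_x=a_x(\ell)\Phi=v_x^<+v_x^>$, $E''=\Pi''_\Lambda$ and $E'=\Pi'_\Lambda-\Pi''_\Lambda$. The orthogonal projectors $E'$ and $E''$ select what comes from the singlet pair and from three or more electrons, respectively. We take $\beta$ from $E'v_z^<$. With $c$ decreased if necessary, and independent of $M$, we get
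\[
\begin{split}
\sum_{I_x\subset\Lambda}\langle W_x\rangle\ge\sum_{I_x\subset\Lambda}\Big[c\|\Pi_x\Phi\|^2&-(1-c)\big(\|E'(v_x-v_z^<)\|^2+\|E''v_x\|^2\big)\Big]\\
&-C_d\sum_J\|\Pi_J\Phi\|^2 .
\end{split}
\]
The two norms in parentheses add up to at most
\[
(1+\eta)\|v_x^>\|^2+(1+\eta^{-1})\big(\|E'(v_x^<-v_z^<)\|^2+\|E''v_x^<\|^2\big).
\]
Fix $\eta$ in terms of $c$ as before, sum over $z$ and divide by $M-R$. The high momenta are paid for by (\ref{budget}). The difference $v_x^<-v_z^<$ contains one more derivative, so its test function has $\|h\|_*^2\le C_Mk^5$. By (\ref{err}) the low momentum terms are at most
\[
C_Mk^5(D+\tau)+C_Mk^3(D+\tau_2(\Lambda)).
\]

Two nearby particles are rare enough to make the second term small as well. If $x$ and $x+r$ are the first two particles of an interval $I$ with left end $z$, then $\nu(x)=\nu(z)$. Hence, by (\ref{rem}), (\ref{star}) and (\ref{P2}),
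\[
\tau_2(I)\le|I|\sup_j\sum_{r=1}^{|I|}\sum_x\|P_{x,j}a_{x+r}a_x\Phi\|^2\le C_I(K+k^4Y^2)\le C_I'(K+\Gamma).
\]
The low momentum terms are thus at most $C_Mk^2(K+\Delta)$. The same bound and (\ref{perm}) show that the end terms contribute at most $C_d(K+\Delta)/(M-R)$. Altogether,
\[
\langle H-\mu N\rangle+\Xi\ge\Big(\frac c2-\frac{C_d}{M-R}-C_Mk^2\Big)(K+\Delta).
\]
Choosing $M$ large and then $k$ small proves (\ref{master}) in case (A) with $1/U+G<0$.

\bigskip
We turn to case (C), where $p=1$. Following \cite{mh}, we treat the valleys as separate chains. Here this is done by an inequality, without a continuum limit. For large $C_0$ the real trigonometric polynomial
\[
\epsilon_\alpha(q)=\epsilon(k_\alpha+q)-s^4(1-C_0s)
\]
is nonnegative, with a single quadratic zero at $q=0$. Choose $q_0$ with $C_0s(q_0)\le1$, so small that distinct sums $k_\alpha+k_\beta$ differ by more than $4q_0$ modulo $2\pi$. Put $\varrho(q)=s^4(1-C_0s)\hat Z(q/k)\ge0$. Then $\epsilon_\alpha+\varrho\le\epsilon(k_\alpha+q)$ for $|q|\le q_0$, with equality for $|q|\le Ak$.

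Embed the modes within $q_0$ of $k_\alpha$ in a separate full copy of the ring, and measure momenta there from $k_\alpha$. On the embedded states $c_{x\sigma}=\sum_\alpha e^{ik_\alpha x}c^\alpha_{x\sigma}+c^\infty_{x\sigma}$, where $c^\infty$ collects the remaining modes. Each of these modes costs a fixed positive energy; let $N_\infty$ be their mean occupation in total. Each chain $\alpha$ is now mapped to particles and spins as before. Its boundary phase $e^{-ik_\alpha L}$ is absorbed in its $T$.

Omitting $c^\infty$ from $c_{x\uparrow}c_{x\downarrow}$ gives an operator $B'_x$ with $\sum_x\|B'_x\Psi\|^2\le2D+4N_\infty$. Terms of $B'_x$ with different sums $k_\alpha+k_\beta$ carry disjoint ranges of total momentum, so they are orthogonal after summation over $x$. We keep only the isolated pairs. The pair $\{\alpha,\alpha\}$ gives the doublon number $D_\alpha$ of chain $\alpha$. The pair $\{\alpha,\beta\}$ gives $\sum_x\|(c^\alpha_{x\uparrow}c^\beta_{x\downarrow}-c^\alpha_{x\downarrow}c^\beta_{x\uparrow})\Psi\|^2\ge2\Gamma_{\alpha\beta}$, where
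\[
\Gamma_{\alpha\beta}=\sum_z\|Q_{z,11}a^\beta_za^\alpha_z\Phi\|^2 .
\]
Here $Q_{z,jj'}$ is the singlet projector of spin $\nu_\alpha(z)+j$ of chain $\alpha$ and spin $\nu_\beta(z)+j'$ of chain $\beta$, set to zero if a chain has no spins. Let $\Gamma_*$ be the sum of $\Gamma_{\alpha\beta}$ over the isolated pairs $\alpha\ne\beta$. For some $U'>0$ independent of $k$, we have shown that
\begin{equation}\label{val}
\langle H-\mu N\rangle\ge\sum_\alpha\langle H_\alpha-\mu N_\alpha\rangle+U'(\Gamma_*+N_\infty),
\end{equation}
where $H_\alpha$ is the Hubbard chain with dispersion $\epsilon_\alpha+\varrho$ and coupling $U'$.

Define $K_\alpha$ and $\Xi_\alpha$ with the dispersion $\epsilon_\alpha+\varrho$, and $W_x$ with $\epsilon_\alpha$ and $U'$. Then (\ref{Kb}) holds for $\epsilon_\alpha$, and hence so does (\ref{rough}). The identity (\ref{id}) acquires one more term, the difference between the electron and particle versions of the hopping $\varrho$. For a hop of length $j$ the two versions agree unless the spin of the interval crossed is less than maximal; for $j\ge L$ this interval is the whole ring. By (\ref{perm}) their difference, summed along the ring, is at most $C(1+j)^4(\tau_\alpha+D_\alpha)$. The Fourier coefficients of $\varrho$ are at most $Ck^9(1+kj)^{-6}$, so the extra term is $O(k^4)(\tau_\alpha+D_\alpha)$. Let $K$, $\Xi$, $\tau$ and $D_*$ denote sums over the chains. Then (\ref{val}) gives
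\begin{equation}\label{val2}
\langle H-\mu N\rangle+\Xi\ge c(K+D_*+\Gamma_*+N_\infty)-Ck^3\tau .
\end{equation}

The exchange between valleys controls $\tau$ better than (\ref{P2}) does. For an isolated pair $\alpha\ne\beta$ put
\[
\|v\|_{jj'}^2=\sum_z\|Q_{z,jj'}v_z\|^2,\qquad \nn v_Q=\sup_{j,j'}\frac{\|v\|_{jj'}}{1+|j|+|j'|}.
\]
The rules (\ref{shift}), (\ref{star}) and (\ref{side}) hold for each of the two indices. On the part $\Phi'$ of $\Phi$ in which some chain has fewer than two spins, (\ref{Kb}) gives $L\|\Phi'\|^2\le C\kappa^2$. All seminorms of $\Phi'$ are then at most $C\kappa$, and so is $(\tau/k)^{1/2}$ by (\ref{P1}). We may therefore assume that every chain has at least two spins.

The transposition of two spins is a product of transpositions along any path that joins them, each step being used at most twice. Since $\|(1-\pi\pi')v\|\le\|(1-\pi)v\|+\|(1-\pi')v\|$ for unitaries, singlet amplitudes obey a triangle inequality along paths, up to a factor two. In particular, $\|\Phi\|_0$ for chain $\alpha$ is at most $2\|\Phi\|_{01}+2\|\Phi\|_{11}$, and $\nn\Phi_Q\le C(\|\Phi\|_{11}+Y_\alpha+Y_\beta)$. With (\ref{P1}) this gives
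\[
Y_\alpha+(\tau_\alpha/k)^{1/2}+\nn\Phi_Q\le C\big(\|\Phi\|_{01}+\|\Phi\|_{10}+\|\Phi\|_{11}+\kappa\big).
\]
Now apply (\ref{car}) and (\ref{side}) twice, as in the proof of (\ref{low}), first in chain $\alpha$ and then in chain $\beta$. Both times take $\tilde F=Z$ and $F(0)=1$. Take $F$ small on $\mathbb R_+$ if the index of that chain is $0$, and small on $\mathbb R_-$ if it is $1$. For any $\delta>0$ and $j,j'\in\{0,1\}$ we find
\[
\|\Phi\|_{jj'}\le C_\delta\big(\|a^\beta[Z]a^\alpha[Z]\Phi\|_{11}+\kappa\big)+(\delta+o(1))\nn\Phi_Q .
\]
The last term is absorbed for small $\delta$. By (\ref{rem}) with $\iota=0$ and $\lambda=k^{2/3}$, $k^2\|a^\beta[Z]a^\alpha[Z]\Phi\|_{11}^2\le2\Gamma_{\alpha\beta}+Ck^{-4/3}K$. Hence
\begin{equation}\label{P3}
\tau_\alpha+kY_\alpha^2+k\nn\Phi_Q^2\le Ck^{-7/3}(K+\Gamma_*).
\end{equation}
Every valley belongs to such a pair, so the error in (\ref{val2}) is $O(k^{2/3})(K+\Gamma_*)$ and can be absorbed.

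\bigskip
We can now draw the conclusions. In all three cases, for fixed small $\mu$, each $l\ge0$ and all large $L$,
\begin{equation}\label{fin}
\langle H-\mu N\rangle+\Xi\ge c_l\sum_x\|B_{x,x+l}\Psi\|^2 ,
\end{equation}
where $c_l>0$ may depend on $\mu$ but not on $L$. In cases (A) and (B) this follows from (\ref{master}), (\ref{P2}) and (\ref{perm}), because $B_{x,x+l}$ vanishes on the kernel of $\Pi_{[x,x+l]}$. In case (C) we expand $B_{x,x+l}$ in valleys. Terms with $c^\infty$ or a doublon are bounded by $N_\infty$ and $D_*$, and the part $\Phi'$ by $K$. What remains are singlet amplitudes of a spin at $x$ and a spin at $x+l$, in any two chains. The graph of isolated pairs is connected, so these spins are joined by a path of bounded length made of steps $Q_{x,11}$ and $P_{x,j}$. Thus (\ref{P3}) and (\ref{val2}) give (\ref{fin}).

Let $\mu$ be the Fermi energy of spinless fermions at a small density $n$. Being a Riemann sum, $\Xi$ is at most $L\int(\mu-\epsilon)_++C=L(\mu n-e_F(n))+C$. Restrict a translation invariant state $\omega$ of density $n$ and energy $e_\omega$ to $L$ sites, and regard it as a density matrix on the ring. Its energy is $Le_\omega+O(1)$. Dividing (\ref{fin}) by $L$ and letting $L\to\infty$, we get
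\[
e_\omega-e_F(n)\ge c_l\,\omega(B_{0l}^\dagger B_{0l})\qquad\mbox{for all }l .
\]
The polarized Fermi sea has energy $e_F(n)$. Hence $e(n)=e_F(n)$, and every ground state is saturated and has the stated momentum distribution.

For a finite ring with odd $N$ in case (A) or (B), take $\mu=\epsilon(\pi N/L)$. Then $k$ is comparable to $N/L$ and $kL$ to $N$, so (\ref{master}) applies for $N_0\le N\le n_0L$. On the grid shifted by $\theta/L$, $|\theta|\le\pi$,
\[
\mu N-\sum_q(\mu-\epsilon)_+=\sum_{|j|\le(N-1)/2}\epsilon\Big(\frac{2\pi j+\theta}L\Big).
\]
Since $\epsilon$ is even and convex near $0$, this is smallest at $\theta=0$, where it is the energy of the polarized Fermi sea. A ground state therefore has $K=\Delta=0$. Then $D=0$, and $\tau=0$ by (\ref{P2}), so $S=N/2$. The multiplet is unique because the shell is closed.

\bigskip
It remains to prove the converse in case (A). Let $1/U+G>0$. Approximating $g-g(0)+4\tilde t/U$ in (\ref{E}), we find a real, even, finitely supported $\chi$ with ${\cal E}:={\cal E}(|r|+\chi)<0$. For $U=\infty$ we take $\chi(0)=0$ and omit the interaction from all formulas.

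Cut $\mathbb Z$ into blocks of length $M>R$. On the two--electron singlet space of a block, let $V$ be the plane rotation that takes $|x-y|$ to the multiple of $|x-y|+\chi(x-y)$ with the same norm. The multiplier is $1+O(M^{-3})$. On all other states of the block let $V=1$. Let $\omega_0$ be the spinless Fermi sea of density $n$ with independent, uniformly random spins, so that $\omega_0(H_x^0)=e_F(n)$. Applying $V$ in every block and averaging over translations gives a trial state of density $n$. It has no doublons if $U=\infty$.

The operator $V^\dagger H_xV-H_x^0$ lives on two adjacent blocks and conserves their electron number. It vanishes if they hold fewer than two electrons, or a triplet pair. At fixed $M$, they hold three or more with probability $O(n^7)$. This follows from Hadamard's inequality for the three--point determinant, written for the fields $a_x$, $a_y-a_x$ and $a_z-a_x$. Expanding the kernel $\sin(\pi nr)/\pi r$ shows that the two--particle part of the Fermi sea, on ordered pairs, is
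\[
\frac{\pi^2n^4}3(y-x)(y'-x')+O(n^6).
\]
The pair is a singlet with probability $1/4$. Passing from ordered pairs to symmetric wave functions gives another factor $1/2$. By (\ref{E2}), the two--electron energy per site of the rotated function, relative to the triplet $x-y$, is ${\cal E}+O(1/M)$; the correction comes from the block ends and the multiplier. Therefore
\[
e(n)\le e_F(n)+\frac{\pi^2n^4}{24}\big({\cal E}+O(1/M)\big)+O_M(n^6).
\]
Taking $M$ large and then $n$ small gives $e(n)\le e_F(n)-cn^4$. Saturated states have energy at least $e_F(n)$, and the theorem is proved.

\bigskip
The low density route thus leads to metallic ferromagnetism on the lattice, and for more bands than its original formulation suggested. Several valleys make an arbitrarily weak repulsion sufficient. With a single valley, hopping past a neighbor can already outweigh superexchange, and it does so above the coupling $-1/G$ whenever $G<0$. Formula (\ref{Uc}) also corrects both numerical conclusions for one minimum. The dilute chain is ferromagnetic for $-t/4<t'<0$ at sufficiently strong coupling, but $U_c$ does not vanish with the density. At $t'=-0.2t$, the case examined in \cite{dn}, its limit is $2t/\sqrt5\approx0.89t$, small enough to be mistaken for zero.

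We have not estimated $n_0$, and we have not treated the borderline $1/U+G=0$. Resonant valleys are also left open. Some condition on them is needed, since at $t=0$ the $t-t'$ model falls apart into two nearest neighbor chains. Finally, the proof uses the order of particles on a line throughout. It says nothing about the triangular and {\it fcc} lattices, which were the original motivation in \cite{mh}.

\section*{ACKNOWLEDGMENTS}
The valley decomposition and the role of the exchange between valleys are due to M\"uller--Hartmann \cite{mh}. Spending the kinetic energy of high momenta on two--body scattering follows Dyson \cite{dyson} and Lieb, Seiringer and Solovej \cite{lss}. Averaging over a sliding box goes back to Conlon, Lieb and Yau \cite{cly}.

\end{document}
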